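\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amsthm,amsfonts}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dist}{\operatorname{dist}}

\title{An intermediate phase for the contact process on hyperbolic
and acylindrically hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a spectral criterion for the contact process on a transitive
graph to lie strictly below its threshold of local survival. We verify
it at the threshold of global survival on every Cayley graph of an
acylindrically hyperbolic group. On these graphs there is therefore an
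interval of infection rates for which the process survives but leaves
every finite set. The result covers all non-elementary hyperbolic
groups, with any finite generating set, and also the regular tilings of
hyperbolic space.
\end{abstract}

\section{Introduction}

The contact process describes an infection on a graph. An infected
vertex recovers at rate $1$ and infects each neighbor at rate
$\lambda$. Started from one vertex, the process may \emph{die out}, it
may \emph{survive locally}, returning to its starting point at
arbitrarily large times, or it may \emph{survive weakly}, living
forever while leaving every finite set. Let $\lambda_1\le\lambda_2$ be
the thresholds of survival and of local survival. They coincide on the
Euclidean lattices, by \textsc{Bezuidenhout and Grimmett} \cite{BG}. On
homogeneous trees of degree at least three they differ, by
\textsc{Pemantle} \cite{Pem}, \textsc{Liggett} \cite{Lig96} and
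\textsc{Stacey} \cite{Sta}. It is a long-standing question whether
$\lambda_1<\lambda_2$ on every nonamenable transitive graph; see
\cite{Lal}, \cite{Lyo} and \cite{Sch} for background. Some homogeneity
is needed, compare with the trees of \textsc{Pemantle and Stacey}
\cite{PS}.

The positive results we know of need either a tree or a large
parameter. \textsc{Lalley and Sellke} \cite{LS} treat anisotropic rates
on homogeneous trees, and \textsc{Huang} \cite{Hua} treats periodic
trees. \textsc{Schonmann} \cite{Sch} assumes that the isoperimetric
constant is large compared with the degree. \textsc{Durrett and Jung}
\cite{DJ} consider a tree-like arrangement of lattices with long range,
and \textsc{Komj\'athy, Seiler and Valesin} \cite{KSV} one of cliques,
under a numerical condition.

We prove that $\lambda_1<\lambda_2$ on every transitive graph on which
an acylindrically hyperbolic group acts properly and cocompactly, see
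Theorem \ref{thm:main}. This includes all Cayley graphs of
non-elementary hyperbolic and relatively hyperbolic groups, of groups
with infinitely many ends and of most mapping class groups. To our
knowledge the result is new already for general Cayley graphs of free
groups and of surface groups. We do not settle the question for all
nonamenable graphs, compare with Remark \ref{rem:limit}.

Our starting point is the criterion of \textsc{M\"uller} \cite{Mue}:
transience of a branching Markov chain is decided by the spectral radius
of its first moment kernel, and this radius is a supremum over finite
subsets. The paper has two parts. In the first we carry the criterion
over to the contact process. The first moment kernel now depends on a
time step, and we show that it has spectral radius less than $1$ for
some time step exactly when the kernel of hitting probabilities has
\emph{finite} spectral radius, see Theorem \ref{thm:crit}. In the second
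part we bound the latter at $\lambda_1$, one finite subset at a time. A
fixed fraction of the points of any finite set carry pairwise disjoint
shadows, and the total probability of hitting such points is bounded.
Removing them layer by layer gives the estimate. The geometry enters
only through Lemmas \ref{lem:large} and \ref{lem:sep}.

Several ingredients have predecessors. Disjoint branches were used for
the critical contact process on a tree by \textsc{Morrow, Schinazi and
Zhang} \cite{MSZ}. The passage from $\lambda_1$ to slightly larger rates
by continuity at a fixed time is due to \textsc{Stacey} \cite{Sta}. For
Bernoulli percolation, \textsc{Hutchcroft} \cite{Hut} obtained the
nonuniqueness phase on hyperbolic graphs from $\ell^2$ bounds and a
lemma of \textsc{Benjamini and Schramm} \cite{BS}, and \textsc{Choi and
Seo} \cite{CS} extended this to acylindrically hyperbolic groups. Lemma
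\ref{lem:sep} is a variant of the geometric lemmas in these papers. Our
use of it is different, since it involves no differential inequality and
applies to any summable supermultiplicative function.

\section{Local extinction on general transitive graphs}

\noindent{\bf General Assumption:} $G=(V,E)$ is an infinite, connected,
vertex-transitive graph of finite degree $d$, with graph distance
$\dist$ and a fixed vertex $o$.

\medskip
We use the graphical representation, see \cite{Lig99}. Each vertex
carries recovery marks at rate $1$. Each directed edge carries a Poisson
process of intensity $1$ on $(0,\infty)^2$, and a point $(t,l)$ is an
infection arrow at time $t$ for all rates $\lambda>l$. This couples all
rates monotonically. Let $\xi^x_t$ be the set of vertices infected at
time $t$ when only $x$ is infected at time $0$.

\begin{defn}
The process \emph{survives} if
$\P(\xi^o_t\ne\emptyset\ \forall t)>0$. It \emph{survives locally} if
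$\P(o\in\xi^o_t\mbox{ for an unbounded set of }t)>0$. The infima of the
rates with these properties are $\lambda_1$ and $\lambda_2$.
\end{defn}

It is standard that $1/d\le\lambda_1\le\lambda_2<\infty$. Moreover, by
the conditional Borel--Cantelli lemma, almost surely either every vertex
or no vertex is infected at an unbounded set of times.

The first moments and the hitting probabilities of the process are
\[
K_t(x,y):=\P(y\in\xi^x_t),\qquad
u(x,y):=\P(y\in\xi^x_t\mbox{ for some }t\ge0).
\]
Both are invariant under the automorphisms of $G$. By self-duality $K_t$
is symmetric. Since $u$ need not be, we also use the \emph{hitting
kernel}
\[
H(x,y):=u(x,y)+u(y,x).
\]
Inequalities between kernels are meant entrywise. Additivity and the
Markov property give
\begin{equation}\label{eq:sub}
K_{t+s}\le K_tK_s .
\end{equation}
Monotonicity and the strong Markov property give
\begin{equation}\label{eq:super}
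u(x,z)\ge u(x,y)\,u(y,z),\qquad
u(x,y)\ge\Big(\frac{\lambda}{1+\lambda}\Big)^{\dist(x,y)} .
\end{equation}
An infected vertex stays infected for a time of mean $1$, so that
\begin{equation}\label{eq:green}
K_t\le u\le\int_0^\infty K_s\,ds .
\end{equation}
Finally, the expected number of chains of $n$ successive arrows that
start at $x$ and lie in the time interval $[0,t]$ is
$(\lambda dt)^n/n!$. A vertex that is infected at rate $\lambda'$ but
not at rate $\lambda<\lambda'$ is the end of a chain that uses one of
the additional arrows. Hence
\begin{equation}\label{eq:rows}
\sum_yK^\lambda_t(x,y)\le e^{\lambda dt},\qquad
\sum_y\big(K^{\lambda'}_t-K^{\lambda}_t\big)(x,y)
\le e^{\lambda'dt}-e^{\lambda dt}.
\end{equation}

\begin{defn}
The \emph{spectral radius} of a symmetric nonnegative kernel $K$ on a
countable set is
\begin{equation}\label{eq:rho}
\rho(K):=\sup_Y\rho(K_Y)\in[0,\infty],
\end{equation}
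where $Y$ runs over the finite subsets and $\rho(K_Y)$ is the largest
eigenvalue of the restriction of $K$ to $Y$.
\end{defn}

Thus $\rho(K)$ is the supremum of $\langle f,Kf\rangle/\|f\|_2^2$ over
finitely supported $f\ge0$, $f\neq0$, and it is the norm of $K$ on
$\ell^2$. In particular $\rho$ is monotone and subadditive, it is at
least every entry of $K$, and it is at most the supremum of the row
sums. By (\ref{eq:sub}) we have
$\rho(K_{t+s})\le\rho(K_t)\rho(K_s)$.

\begin{rem}
For irreducible $K$ this is the spectral radius of \cite{Mue}, the least
$r$ for which $Kf\le rf$ has a positive solution. At the times
$0,s,2s,\dots$ the contact process is dominated by the branching Markov
chain that replaces a particle at $x$ by an independent copy of
$\xi^x_s$. This chain has first moments $K_s$. Condition (ii) below is
the strict form of the transience criterion of \cite{Mue} for it.
\end{rem}

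\begin{thm}\label{thm:crit}
For each $\lambda>0$ the following are equivalent.
\begin{itemize}
\item[(i)] $\rho(H)<\infty$.
\item[(ii)] $\rho(K_s)<1$ for some $s>0$.
\item[(iii)] There are $C,\gamma>0$ such that
$\rho(K_t)\le Ce^{-\gamma t}$ for all $t\ge0$.
\end{itemize}
\end{thm}

\begin{proof}
By (\ref{eq:sub}) and (\ref{eq:rows}) we have
$\rho(K_{ns+r})\le\rho(K_s)^ne^{\lambda ds}$ for $0\le r<s$. So (ii)
implies (iii). By (\ref{eq:green}), (iii) implies (i).

Assume (i). If local survival had probability $a>0$, then $H(o,y)\ge a$
for all $y$. This is impossible because $H(o,\cdot)\in\ell^2$. Thus each
vertex is infected only at a bounded set of times, and
\begin{equation}\label{eq:pointwise}
\lim_{t\to\infty}K_t(o,y)=0\qquad\forall y\in V.
\end{equation}

The idea is that kernels $K_t$ at very different times live on disjoint
annuli, so that many of them fit below $H$ at once. Fix an integer
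$J>\rho(H)+2$ and put $t_0=r_0=0$. For $j=1,\dots,J$ choose first an
integer $t_j>t_{j-1}$, using (\ref{eq:pointwise}), and then
$r_j>r_{j-1}$, using (\ref{eq:rows}), such that
\[
\sum_{y:\,\dist(o,y)\le r_{j-1}}K_{t_j}(o,y)\le\frac1J,\qquad
\sum_{y:\,\dist(o,y)>r_j}K_{t_j}(o,y)\le\frac1J .
\]
By transitivity and $K_{t_j}\le H$,
\[
K_{t_j}(x,y)\le H(x,y)\,\mathbf 1\{r_{j-1}<\dist(x,y)\le r_j\}+E_j(x,y),
\]
where $E_j$ is a symmetric nonnegative kernel with row sums at most
$2/J$. The kernel $M:=K_{t_1}+\dots+K_{t_J}$ therefore satisfies
\[
\rho(M)\le\rho(H)+2<J.
\]
On the other hand, (\ref{eq:sub}) gives
\[
M^n=\sum_{j_1,\dots,j_n}K_{t_{j_1}}\cdots K_{t_{j_n}}
\ge\sum_{j_1,\dots,j_n}K_{t_{j_1}+\dots+t_{j_n}} .
\]
The last sum has $J^n$ terms, whose times are integers between $1$ and
$nt_J$. Some time $s_n$ occurs at least $J^n/(nt_J)$ times. Hence
\[
\rho(K_{s_n})\le nt_J\big(\rho(M)/J\big)^n,
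\]
which is less than $1$ for large $n$.
\end{proof}

\subsection{The criterion is an open condition}

Condition (i) involves all times and may be checked at a critical rate.
Condition (ii) involves one time and is stable under perturbation.

\begin{cor}\label{cor:open}
If $\rho(H)<\infty$ at the rate $\lambda$, then condition (iii) holds at
some rate $\lambda'>\lambda$, and $\lambda_2\ge\lambda'$.
\end{cor}

\begin{proof}
Take $s$ with $\rho(K^\lambda_s)<1$. By (\ref{eq:rows}),
\[
\rho(K^{\lambda'}_s)\le\rho(K^\lambda_s)+e^{\lambda'ds}-e^{\lambda ds}<1
\]
if $\lambda'>\lambda$ is close enough to $\lambda$. So (iii) holds at
$\lambda'$. At this rate, the probability that $o$ is infected at some
time in $[n,n+1]$ is at most $e\,K_{n+1}(o,o)$, since with conditional
probability at least $e^{-1}$ it then stays infected until time $n+1$.
These probabilities are summable, and there is no local survival.
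\end{proof}

\section{The contact process on acylindrically hyperbolic groups}

We now verify condition (i) at $\lambda=\lambda_1$. We begin with the
class of graphs and the results that we quote.

\subsection{The model}

An isometric action of a group $\Gamma$ on a metric space is
\emph{acylindrical} if for every $\eps>0$ there are $R_0$ and $N$ such
that, for any two points at distance at least $R_0$, at most $N$ group
elements move both points by at most $\eps$. The group is
\emph{acylindrically hyperbolic} if it has a non-elementary acylindrical
action on a Gromov hyperbolic space. Such an action has infinitely many
independent loxodromic elements. We refer to \textsc{Osin} \cite{Osi}
for this fact and for examples.

From now on we assume that an acylindrically hyperbolic group $\Gamma$
acts on the transitive graph $G$ by automorphisms, with finite vertex
stabilizers and finitely many orbits. The main example is a Cayley graph
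of $\Gamma$ with respect to a finite generating set. Another is the
graph of a regular tiling of hyperbolic space by compact cells, with its
symmetry group.

We rely on two theorems. The first is the sharpness of the lower phase
transition.

\begin{thm}[\textsc{Aizenman and Jung} \cite{AJ}]\label{thm:AJ}
On a transitive graph of finite degree,
$\int_0^\infty\E|\xi^o_t|\,dt<\infty$ for every $\lambda<\lambda_1$.
\end{thm}

\begin{thm}[\textsc{Balasubramanya} \cite{Bal}]\label{thm:Bal}
An acylindrically hyperbolic group has a generating set, possibly
infinite, whose Cayley graph $X$ is quasi-isometric to a tree and
carries a non-elementary acylindrical action of the group by left
multiplication.
\end{thm}

The graph $X$ is only an auxiliary object; the process runs on $G$. We
write $|g|$ for the distance in $X$ from the identity to $g$, and
\[
(g|h):=\tfrac12\big(|g|+|h|-|g^{-1}h|\big)\ge0
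\]
for the Gromov product. Expanding the definition gives
\begin{align}
(g|gh)&=|g|-(g^{-1}|h),\label{eq:id1}\\
(yg|yh)&=|y|+(g|h)-(y^{-1}|g)-(y^{-1}|h).\label{eq:id2}
\end{align}
By the triangle inequality, every vertex $z$ on a geodesic from $g$ to
$h$ has $|z|\ge(g|h)$. Since $X$ is hyperbolic, some such vertex has
$|z|\le(g|h)+O(1)$. Since $X$ is quasi-isometric to a tree, every path
from $g$ to $h$ comes within a bounded distance of this vertex; this is
the bottleneck property, see \cite{Man}. So there is an integer
$\Delta\ge1$ such that
\begin{equation}\label{eq:bottle}
\mbox{every path in $X$ from $g$ to $h$ has a vertex $z$ with }
|z|\le(g|h)+\Delta .
\end{equation}
Applied to a concatenation of two geodesics, this gives
\begin{equation}\label{eq:hyp}
(g|h)\ge\min\{(g|k),(k|h)\}-\Delta\qquad\forall g,h,k\in\Gamma .
\end{equation}

\subsection{Shadows and separated sets}

Fix three independent loxodromic elements $a_1,a_2,a_3$. There is an
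integer $D$ with $(a_i^m|a_j^n)\le D$ for all $i\ne j$ and $m,n\in\Z$.
Put
\[
L:=\max_i|a_i|,\qquad B:=D+2\Delta,\qquad \eps:=2(3B+L+\Delta),
\]
and let $R_0$ and $N$ be the constants of acylindricity for this $\eps$.
Fix an integer $R>\max\{4B,R_0\}$ and put $S:=R-3B$, so that $S>B$. For
each $i$ choose a power $p_i$ of $a_i$ with $R\le|p_i|\le R+L$. By
(\ref{eq:hyp}), for every $g\in\Gamma$,
\begin{equation}\label{eq:one}
\begin{split}
&(g|p_i)>D+\Delta\quad\mbox{for at most one }i,\\
&(g|p_i^{-1})>D+\Delta\quad\mbox{for at most one }i.
\end{split}
\end{equation}

\begin{defn}
The \emph{shadow} of $p_i$ is
\[
U_i:=\{g\in\Gamma:\ (g|p_i)\ge|p_i|-B\}.
\]
A finite set $Y\subset\Gamma$ is \emph{separated} if there are indices
$i(y)\in\{1,2,3\}$ such that the sets $yU_{i(y)}$, $y\in Y$, are
pairwise disjoint.
\end{defn}

The first lemma says that three translates of a shadow cover the group.

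\begin{lem}\label{lem:large}
For every $i$ and every $h\in\Gamma$ there is an index $j$ with
$p_ip_jh\in U_i$.
\end{lem}

\begin{proof}
By (\ref{eq:one}) some $j$ satisfies both $(p_j^{-1}|h)\le D+\Delta$ and
$(p_j|p_i^{-1})\le D+\Delta$. By (\ref{eq:id1}) the first inequality
gives $(p_j|p_jh)\ge R-B>B$. By (\ref{eq:hyp}) the second gives
\[
\min\{(p_j|p_jh),(p_jh|p_i^{-1})\}\le B .
\]
Hence $(p_i^{-1}|p_jh)\le B$. By (\ref{eq:id1}) this means that
$p_ip_jh\in U_i$.
\end{proof}

The second lemma is a coarse version of the fact that a finite tree has
more leaves than branch points.

\begin{lem}\label{lem:sep}
Every finite set $F\subset\Gamma$ has a separated subset $Y$ with
$|Y|\ge c|F|$, where $c:=1/(6NR)$.
\end{lem}

\begin{proof}
Let $F\neq\emptyset$. A \emph{node of level $n\ge0$} is a connected
component of the subgraph of $X$ induced on $\{g:|g|\ge n\}$; nodes of
different levels are regarded as distinct. Each node of level $n+1$ lies
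in a unique node of level $n$, its parent. The nodes thus form a rooted
tree, and two nodes are disjoint unless one is an ancestor of the other.
By (\ref{eq:bottle}) and the remarks preceding it,
\begin{equation}\label{eq:nodes}
(g|h)\ge n\ \Longrightarrow\ g,h\mbox{ lie in one node of level }n
\ \Longrightarrow\ (g|h)\ge n-\Delta .
\end{equation}

\emph{Step 1: two nodes for each point.} By (\ref{eq:one}) we can choose
for each $y\in F$ a set $I(y)$ of two indices $i$ with
$(y^{-1}|p_i)\le D+\Delta$. Let $i\in I(y)$ and $g\in U_i$. Since
$(g|p_i)\ge R-B>B$, inequality (\ref{eq:hyp}) forces $(y^{-1}|g)\le B$.
Then (\ref{eq:id2}) gives
\[
(yg|yp_i)\ge|y|+R-3B=|y|+S .
\]
So $yU_i$, which contains $yp_i$, lies in a single node of level
$|y|+S$. We call it $\nu(y,i)$.

The two nodes of $y$ are distinct. Indeed, for $i\ne j$ identity
(\ref{eq:id2}) gives $(yp_i|yp_j)\le|y|+D<|y|+S-\Delta$, and
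(\ref{eq:nodes}) applies. Write $n^-:=\max\{n-B,0\}$. If $|y|=n$, then
$(y|yp_i)\ge n^-$ by (\ref{eq:id1}). Hence
\begin{equation}\label{eq:anc}
y\mbox{ lies in the ancestor of }\nu(y,i)\mbox{ at level }n^- .
\end{equation}

\emph{Step 2: each node arises from at most $3N$ pairs $(y,i)$.} Suppose
that $\nu(y,i)=\nu(y',i)$. Then $|y|=|y'|=:n$. By (\ref{eq:anc}) and
(\ref{eq:nodes}) we have $(y|y')\ge n-B-\Delta$, so $y$ and $y'$ are at
distance at most $2(B+\Delta)\le\eps$. Furthermore
$(yp_i|y'p_i)\ge n+S-\Delta$, while $|yp_i|$ and $|y'p_i|$ are at most
$n+R+L$. So $yp_i$ and $y'p_i$ are at distance at most
$2(R+L-S+\Delta)=\eps$. The element $y^{-1}y'$ therefore moves both the
identity and $p_i$ by at most $\eps$. As $|p_i|\ge R_0$, there are at
most $N$ such elements.

\emph{Step 3: counting leaves.} Let $T$ be the finite tree that consists
of the nodes $\nu(y,i)$ with $y\in F$ and $i\in I(y)$, together with
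their ancestors. Let $\ell$ be its number of leaves. Let $m_n$ be the
number of nodes of $T$ at level $n$ plus the number of leaves of $T$ at
levels less than $n$. The sequence $m_n$ increases from $1$ to $\ell$.

Fix $n$ and put $F_n:=\{y\in F:|y|=n\}$. Each node of $T$ at level $n^-$
accounts for at least one of the nodes counted by $m_{n+S}$, namely a
descendant or itself. Suppose that such a node contains $k\ge1$ points
of $F_n$. By Steps 1 and 2 it has at least $\max\{2,2k/(3N)\}$
descendants in $T$ at level $n+S$. It therefore contributes at least
$k/(3N)$ to $m_{n+S}-m_{n^-}$. By (\ref{eq:anc}) every point of $F_n$
lies in a node of $T$ at level $n^-$. Hence
\[
|F_n|\le3N\,(m_{n+S}-m_{n^-}).
\]
When we sum over $n$, each increment $m_{k+1}-m_k$ appears at most
$S+B\le R$ times. Thus $|F|\le3NR\,\ell$.

Each leaf of $T$ is of the form $\nu(y,i)$, and distinct leaves are
disjoint. Choose one pair $(y,i)$ for each leaf. A point $y$ occurs in
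at most two of these pairs, so at least $\ell/2$ points occur. Since
$yU_i\subset\nu(y,i)$, they form a separated set.
\end{proof}

\subsection{The spectral radius of the hitting kernel and the
intermediate phase}

We can now state the main result.

\begin{thm}\label{thm:main}
Let $G$ be a connected transitive graph of finite degree on which an
acylindrically hyperbolic group acts with finite vertex stabilizers and
finitely many orbits. Then
\[
\lambda_1<\lambda_2 .
\]
More precisely, there are $\lambda'>\lambda_1$ and $C,\gamma>0$ such
that $\rho(K_t)\le Ce^{-\gamma t}$ for all $\lambda\le\lambda'$ and all
$t\ge0$.
\end{thm}

\begin{rem}
In particular $\P(y\in\xi^x_t)\le Ce^{-\gamma t}$ for all $x$ and $y$,
throughout an interval of rates at which the process survives. The
theorem also gives the triangle condition at $\lambda_1$:
\[
\int_0^\infty\!\!\int_0^\infty(K_sK_tK_{s+t})(o,o)\,ds\,dt<\infty .
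\]
\end{rem}

The proof takes three lemmas. The first two concern an arbitrary
function $w:\Gamma\to(0,\infty)$ with
\begin{equation}\label{eq:w}
w(gh)\ge w(g)\,w(h)\quad\forall g,h\in\Gamma,\qquad
\sum_{g\in\Gamma}w(g)<\infty .
\end{equation}
Lemma \ref{lem:kraft} bounds its sums over separated sets, and Lemma
\ref{lem:peel} deduces a bound on the spectral radius. Neither bound
depends on the value of $\sum_gw(g)$. This allows us to let $\lambda$
increase to $\lambda_1$ in Lemma \ref{lem:H}. We write
\[
W(x,y):=w(x^{-1}y)+w(y^{-1}x),\qquad
\eta(w):=\min_{i,j}\,\min\big\{w(p_ip_j),\,w((p_ip_j)^{-1})\big\}.
\]

\begin{lem}\label{lem:kraft}
If $w$ satisfies (\ref{eq:w}), then for every separated set $Y$ and
every $x\in\Gamma$,
\[
\sum_{y\in Y}W(x,y)\le\frac{6}{\eta(w)} .
\]
\end{lem}

\begin{proof}
Put $w(A):=\sum_{g\in A}w(g)$. Fix $i$. Lemma \ref{lem:large} provides a
map $h\mapsto p_ip_{j(h)}h$ from $\Gamma$ to $U_i$. It is at most
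three-to-one, and $w(p_ip_{j(h)}h)\ge\eta(w)\,w(h)$. Hence
$w(U_i)\ge\eta(w)\,w(\Gamma)/3$. The sets $x^{-1}yU_{i(y)}$, $y\in Y$,
are pairwise disjoint, so that
\[
w(\Gamma)\ge\sum_{y\in Y}w\big(x^{-1}yU_{i(y)}\big)
\ge\sum_{y\in Y}w(x^{-1}y)\,w(U_{i(y)})
\ge\frac{\eta(w)\,w(\Gamma)}{3}\sum_{y\in Y}w(x^{-1}y).
\]
Since $0<w(\Gamma)<\infty$, the last sum is at most $3/\eta(w)$. The
function $g\mapsto w(g^{-1})$ also satisfies (\ref{eq:w}), with the same
$\eta$. Adding the two bounds gives the claim.
\end{proof}

\begin{lem}\label{lem:peel}
There is a constant $C_0$, independent of $w$, such that
$\rho(W)\le C_0/\eta(w)$ for all $w$ satisfying (\ref{eq:w}).
\end{lem}

\begin{proof}
Put $b:=6/\eta(w)$ and $W(A,A'):=\sum_{x\in A,\,y\in A'}W(x,y)$. We peel
a finite set $Z$ as follows. Let $Z_1:=Z$. Given $Z_k$, choose by Lemma
\ref{lem:sep} a separated set $Y_k\subset Z_k$ with $|Y_k|\ge c|Z_k|$,
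and put $Z_{k+1}:=Z_k\setminus Y_k$. Then $|Z_{k+1}|\le(1-c)^k|Z|$, and
the layers $Y_k$ partition $Z$. For any two points of $Z$ there is a $k$
such that one lies in $Y_k$ and the other in $Z_k$. By the symmetry of
$W$ and Lemma \ref{lem:kraft},
\begin{equation}\label{eq:diag}
W(Z,Z)\le2\sum_kW(Z_k,Y_k)\le2b\sum_k|Z_k|\le\frac{2b}{c}\,|Z| .
\end{equation}

Next let $A$ and $Z$ be finite with $1\le|A|\le|Z|$, and put
$k:=\lceil c^{-1}\log(|Z|/|A|)\rceil$. Then $|Z_{k+1}|\le|A|$. We apply
Lemma \ref{lem:kraft} to each of the first $k$ layers of $Z$, and
(\ref{eq:diag}) to the set $A\cup Z_{k+1}$. This gives
\begin{equation}\label{eq:off}
W(A,Z)\le kb\,|A|+\frac{4b}{c}\,|A|
\le\frac bc\,|A|\Big(5+\log\frac{|Z|}{|A|}\Big).
\end{equation}

It remains to pass from sets to functions, as in the Marcinkiewicz
interpolation theorem. Let $f\ge0$ be finitely supported. Enumerate
$\Gamma$ as $x_1,x_2,\dots$ so that $f(x_n)$ is nonincreasing, and put
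\[
A_j:=\{x_n:\ 2^j\le n<2^{j+1}\},\qquad \alpha_j:=2^{j/2}f(x_{2^j}),
\qquad j\ge0 .
\]
Then $|A_j|=2^j$ and $f\le2^{-j/2}\alpha_j$ on $A_j$. Moreover
$\alpha_0^2=f(x_1)^2$, and
$\alpha_j^2\le2\sum_{2^{j-1}<n\le2^j}f(x_n)^2$ for $j\ge1$. Hence
$\sum_j\alpha_j^2\le2\|f\|_2^2$. By (\ref{eq:off}) and the
Cauchy--Schwarz inequality,
\begin{align*}
\langle f,Wf\rangle
&\le2\sum_{i\le j}2^{-(i+j)/2}\alpha_i\alpha_j\,W(A_i,A_j)
\le\frac{2b}{c}\sum_{i\le j}\alpha_i\alpha_j\,2^{-(j-i)/2}(5+j-i)\\
&\le\frac{4b}{c}\,\|f\|_2^2\sum_{l\ge0}2^{-l/2}(5+l).
\end{align*}
The series converges, and the claim follows from (\ref{eq:rho}).
\end{proof}

\begin{lem}\label{lem:H}
At $\lambda=\lambda_1$ we have $\rho(H)<\infty$.
\end{lem}

\begin{proof}
Let $\lambda\in[\lambda_1/2,\lambda_1)$ and put $w(g):=u(o,go)$. By
(\ref{eq:super}) and invariance,
\[
w(gh)\ge u(o,go)\,u(go,gho)=w(g)\,w(h).
\]
The stabilizer $\Gamma_o$ of $o$ is finite, so (\ref{eq:green}) and
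Theorem \ref{thm:AJ} give
\[
\sum_gw(g)\le|\Gamma_o|\int_0^\infty\E|\xi^o_t|\,dt<\infty .
\]
Thus $w$ satisfies (\ref{eq:w}). With
$\kappa:=\lambda_1/(2+\lambda_1)$ we have
$u(x,y)\ge\kappa^{\dist(x,y)}$. Hence $\eta(w)$ is bounded below
uniformly in $\lambda$, and Lemma \ref{lem:peel} gives $\rho(W)\le C_1$
with $C_1$ independent of $\lambda$.

We now return from $\Gamma$ to $V$. As there are finitely many orbits,
there is an $r$ such that for each $x\in V$ we can choose
$g_x\in\Gamma$ with $\dist(x,g_xo)\le r$. The map $x\mapsto g_x$ is at
most $v$-to-one, where $v$ is the volume of a ball of radius $r$ in $G$.
By (\ref{eq:super}),
\[
w(g_x^{-1}g_y)=u(g_xo,g_yo)\ge\kappa^{2r}u(x,y),
\]
and so $H(x,y)\le\kappa^{-2r}W(g_x,g_y)$. For a finitely supported
$f\ge0$ on $V$ put $\tilde f(g):=\sum_{x:\,g_x=g}f(x)$. Then
\begin{equation}\label{eq:unif}
\langle f,Hf\rangle\le\kappa^{-2r}\langle\tilde f,W\tilde f\rangle
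\le\kappa^{-2r}C_1v\,\|f\|_2^2 .
\end{equation}

An infection path at rate $\lambda_1$ uses finitely many arrows, and
these are present at all rates close enough to $\lambda_1$. Therefore
each entry of $H$ increases to its value at $\lambda_1$ as
$\lambda\uparrow\lambda_1$. The left side of (\ref{eq:unif}) is a finite
sum, so the inequality persists at $\lambda_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:H}, Corollary \ref{cor:open} applies at $\lambda_1$.
It gives $\lambda'>\lambda_1$ with $\lambda_2\ge\lambda'$ and the
exponential bound at $\lambda'$. The bound for smaller rates follows by
monotonicity.
\end{proof}

\begin{rem}\label{rem:limit}
By Corollary \ref{cor:open}, the question for a general nonamenable
transitive graph would be answered by the conclusion of Lemma
\ref{lem:H}. Our route to it does not extend to all groups. On the
product of $\Z$ with the free group of rank two, let
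$w(n,g):=e^{-\delta|n|}\,4^{-|g|}$, where $|g|$ is the usual word length.
This function satisfies (\ref{eq:w}), and on any fixed finite set it is
bounded below uniformly in $\delta\in(0,1)$. However
$\rho(W)\ge\sum_ne^{-\delta|n|}$ tends to infinity as $\delta\to0$. Such
groups require information about the process beyond (\ref{eq:w}).
\end{rem}

\end{document}
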